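\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{main*}{Theorem \ref{T:main}}
\newtheorem*{normal*}{Theorem \ref{T:normal}}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\run}{\operatorname{run}}
\newcommand{\ang}{\operatorname{ang}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\wt}{\widetilde}

\title{\textbf{Atoroidal surface bundles and hyperbolic groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a surface bundle over a surface whose fundamental group has no Baumslag--Solitar subgroup and yet embeds in no word hyperbolic group.

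The monodromy is a purely pseudo-Anosov surface group with a finitely generated nonabelian subgroup normalized by a reducible mapping class of infinite order. It follows that a finitely generated purely pseudo-Anosov group need not lie in any convex cocompact group, need not act metrically properly on the curve complex, and may have limit laminations that do not fill.
\end{abstract}

\section{Introduction}

Let $S$ be a closed orientable surface of genus at least two, and let $z\in S$. A subgroup $G$ of the mapping class group $\Mod(S)$ has a preimage $\Gamma_G$ in $\Mod(S,z)$, and J.~Birman's exact sequence restricts to
\[
1\to\pi_1(S,z)\to\Gamma_G\to G\to 1 .
\]
If $G$ is a closed surface group, then $\Gamma_G$ is the fundamental group of a surface bundle over a surface. If $G$ is \textbf{purely pseudo-Anosov}, meaning here that each nontrivial element is pseudo-Anosov, then $\Gamma_G$ has no Baumslag--Solitar subgroup \cite[Theorem 8.1]{KLsurvey}. Our main result is the following.

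\begin{main*}
For some $S$ there is a purely pseudo-Anosov closed surface group $G<\Mod(S)$ such that $\Gamma_G$ embeds in no word hyperbolic group.
\end{main*}

By work of B.~Farb and L.~Mosher \cite{FM} and U.~Hamenst\"adt \cite{Ham}, the group $\Gamma_G$ is hyperbolic exactly when $G$ is convex cocompact. This in turn holds exactly when $G$ is finitely generated and its orbit map to the curve complex is a quasiisometric embedding \cite{Ham,KLshadows}. Question 1.5 of \cite{FM} asks whether finitely generated free purely pseudo-Anosov groups are convex cocompact. Kent, Leininger, and Schleimer \cite{KLS} proved that they are when they lie in the kernel of Birman's sequence. The answer is also affirmative in several other ambient groups \cite{DKL,KMT,LR,Ryang}, and for undistorted subgroups \cite{BBKL}. The first purely pseudo-Anosov surface groups were found by Kent and Leininger \cite{KLatoroidal}.

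Behind that question stands one of M.~Gromov: is a group with a finite classifying space and no Baumslag--Solitar subgroup hyperbolic? G.~Italiano, B.~Martelli, and M.~Migliorini \cite{IMM} showed that it need not be. Their example is a distorted subgroup of a hyperbolic group, and that is why it has no Baumslag--Solitar subgroup. In the same way, distorted subgroups of convex cocompact groups supply badly behaved purely loxodromic groups in real hyperbolic geometry; see for instance \cite{Dular}. One could still hope that this is the only source of trouble, so that both questions have affirmative answers after passing to a larger group. Theorem \ref{T:main} shows that neither does, even for surface bundles over surfaces.

The obstruction comes from a mapping class outside $G$.

\begin{normal*}
For some $S$ there are a purely pseudo-Anosov closed surface group $G<\Mod(S)$, a finitely generated nonabelian free subgroup $F<G$, and a reducible mapping class $c$ of infinite order with $cFc^{-1}=F$.
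\end{normal*}

In Kleinian terms, $F$ is a fiber subgroup whose monodromy is an accidental parabolic. Compare the normal subgroups of geometrically finite groups in $\mathbb H^4$ constructed by M.~Kapovich and L.~Potyagailo \cite{KP}. In particular, $F$ answers the question of Farb and Mosher negatively. It also lacks two much weaker properties, which every subgroup of a convex cocompact group has.

\begin{corollary*}
The orbit map from $F$ to the curve complex is not metrically proper. The limit set of $F$ in $\mathcal{PML}(S)$ contains a lamination that does not fill.
\end{corollary*}

\begin{proof}[Proof of the Corollary from Theorem \ref{T:normal}]
Replace $c$ by a power fixing an essential simple closed curve $\alpha$, and let $1\ne u\in F$. No nontrivial power of $c$ commutes with $u$, so the elements $c^nuc^{-n}$ of $F$ are distinct. They all move $\alpha$ the same distance.

Let $\lambda^\pm$ be measured laminations representing the fixed points of $u$. The sum of their lengths is a proper function on Teichm\"uller space, so one of the sequences $c^n\lambda^\pm$ is unbounded in $\mathcal{ML}(S)$. Its terms represent points of the limit set, and their intersection number with $\alpha$ is constant. So some projective limit has intersection number zero with $\alpha$.
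\end{proof}

\medskip

The construction starts from a classical property of irregular dihedral branched covers: an arc between two branch points can have an arc as its full preimage, and then a power of the half twist about it lifts to the identity. For three-fold covers this is the Montesinos move; see \cite{BE}. We use it to map finite index subgroups of graph products of finite groups to mapping class groups. Theorem \ref{T:pA} is a criterion for the images to be pseudo-Anosov. Its proof is modeled on ping-pong with large twists, as in T.~Koberda's \cite{Kob}, and on J.~Behrstock's inequality \cite{Beh}. The criterion allows some of the twists to be switched off, and this lets us make one chosen element reducible while a surface group remains purely pseudo-Anosov. We do not estimate the genus of $S$.

\section{Definitions and conventions}

\subsection{Pentagon products}\label{S:pentagon}

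A \textbf{type} is an element of $\Z/5$. Two types are \textbf{adjacent} if they differ by $\pm1$ and \textbf{transverse} if they differ by $\pm2$. The \textbf{pentagon product} $W$ of groups $E_v$, $v\in\Z/5$, is their free product modulo the relations that groups of adjacent types commute.

A \textbf{syllable} is a nontrivial element of some $E_v$. A \textbf{shuffle} of a finite or biinfinite word in syllables is a reordering that only changes the relative order of syllables of adjacent types. A word is \textbf{reduced} if no shuffle has consecutive syllables of the same type; see \cite{Green}. A nonempty finite word $w$ is \textbf{periodically reduced} if $w^\infty=\cdots www\cdots$ is reduced.

Suppose the $E_v$ are finite and nontrivial. Then $W$ acts on a CAT($-1$) building $X$ whose chambers are regular right-angled pentagons indexed by $W$. The chambers of a coset $gE_v$ share an edge of type $v$; see \cite{Bourdon}. A gallery is geodesic exactly when its word is reduced. A \textbf{wall} is a component of the union of the edges of one type. Walls are convex trees, and a geodesic gallery crosses each at most once. A nontrivial element of the kernel of $W\to\prod E_v$ is conjugate to a periodically reduced word, so it preserves a biinfinite geodesic gallery. Quasiconvex subgroups of $W$ are separable, by a theorem of F.~Haglund \cite{Hag}.

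\subsection{Slit surfaces}

Now label the sides of a regular right-angled pentagon $0,2,4,1,3$ in cyclic order, so that sides of adjacent types are \emph{disjoint}. Its double is an orbifold $O=\HH/\Delta$, a sphere with five cone points of order two. The preimage of the sides is a union of geodesics, which we call \textbf{lines}. Each line has a type. Distinct lines of equal or adjacent types are disjoint. A line of type $v$ is crossed orthogonally by lines of types $v+2$ and $v-2$ alternately, at intervals of length less than $1.1$. The crossings, or \textbf{vertices}, are the centers of the half turns in $\Delta$.

We need two further features of this tiling. First, each component of the complement of the lines of types $0$ and $2$ contains a single line of type $1$ and lies within distance $2$ of it. Indeed, it is the orbit of a pentagon under the reflections in the sides $4,1,3$. Second, there is an $\epsilon\in(0,\pi/4)$, now fixed, such that a geodesic meeting a line at an angle less than $\epsilon$ crosses, within distance $3$, a line of each transverse type at an angle at least $\pi/4$.

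A \textbf{slit surface} is a finite cover $Y=\HH/\Lambda$ of $O$ such that every line contains the center of a half turn in $\Lambda$. These centers and their images are the \textbf{poles}. Each line projects to an embedded arc between two distinct poles, called a \textbf{slit}. We say $Y$ is \textbf{$R$--sparse} if distinct poles in $\HH$ are more than $R$ apart. The symbols $\pi_1(Y)$ and $\wt Y$ refer to the fundamental group and universal cover of the \emph{underlying closed surface}. Lifts of poles and slits to $\wt Y$ are again called poles and slits.

\subsection{Constants}

A constant is \textbf{uniform} if it does not depend on $R$ or on the $R$--sparse surface in question, provided $R$ is large enough. We impose finitely many lower bounds on $R$, usually without comment. Two quasiconvex sets in a hyperbolic space have \textbf{bounded overlap} if the nearest point projection of each to the other has bounded diameter. We make free use of the fact that, in a hyperbolic space, a path that is a quasigeodesic on a large enough scale is a global quasigeodesic.

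\section{Dihedral covers}\label{S:dihedral}

Let $B=\HH/\Lambda$ be a slit surface with an even number $n\ge4$ of poles. Fix a homomorphism $\Lambda\to\{\pm1\}$ that is nontrivial on every half turn. For odd $N$, a \textbf{coloring} modulo $N$ is an action $\chi$ of $\Lambda$ on $\Z/N$ by maps $x\mapsto\pm x+a$ with these signs. Integer colorings are defined in the same way. We write $Y_\chi\to B$ for the $N$--sheeted cover given by $\chi$.

List the half turns of $\Lambda$ along a line in order as $t_k$, $k\in\Z$. There are $a,u\in\Z/N$ such that
\begin{equation}\label{E:centers}
\chi(t_k)\ \text{ is the reflection fixing }\ a+ku .
\end{equation}
Call $\chi$ \textbf{proper} if $u$ is a unit for every line. In that case each point of $\Z/N$ is fixed by $t_k$ for exactly one residue $k$ modulo $N$. So $Y_\chi$ is a connected slit surface, it has one pole over each pole of $B$, and \emph{the preimage of each slit is a single slit}, $N$ times as long.

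\begin{lemma}\label{L:color}
Take finitely many geodesic segments joining distinct poles in $\HH$, with no poles in their interiors. Suppose each projects to an embedded arc in $B$, or to an embedded loop bounding a closed disk that misses some pole. Then there is an integer coloring that assigns different reflections to the two ends of each segment.
\end{lemma}

\begin{proof}
Integer colorings form a group of cocycles, and each requirement is that a homomorphism from this group to $\Z$ not vanish. So it suffices to treat one segment. In a standard presentation of $\Lambda$ with half turns $s_1,\dots,s_n$, a coloring may be chosen freely on all generators but $s_n$, since the long relation then makes $s_n$ a reflection.

For an arc, we may take its two half turns to be $s_1$ and $s_2$. For a loop, we may take them to be $s_1$ and $gs_1g^{-1}$, where $g=s_2\cdots s_k$ and $k<n$. Here $k\ge2$, as the two half turns are distinct. In both cases, give $s_2$ the center $1$ and the other $s_i$ with $i<n$ the center $0$.
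\end{proof}

Applied to the slits, the lemma gives an integer coloring that is proper modulo every power of every large prime.

\begin{proposition}\label{P:sparse}
For every $R$ there is an $R$--sparse slit surface of positive genus whose number of poles is a multiple of six.
\end{proposition}

\begin{proof}
Take the double cover of $O$ branched at two cone points not joined by a side. Every side has an endpoint at one of the other three, so this is a slit surface with six poles. A proper coloring modulo a prime $p$ gives a slit surface with six poles and genus $(p-1)/2$.

Distances between vertices form a discrete set. So it suffices to show that if $B$ has positive genus and its least distance between poles in $\HH$ is $d$, then some cover of the required kind has no two poles at distance $d$. Pass to an unbranched cover in which every loop of length at most $d$ is nullhomotopic, and then to an unbranched double cover of that. Two segments of length $d$ between poles cannot meet in their interiors unless they coincide, or there would be two poles less than $d$ apart. So each such segment projects to an embedded arc or loop. The loops bound disks, which miss a pole because of the last double cover.

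Apply Lemma \ref{L:color} to these segments and to the slits, and reduce modulo a large prime. The two reflections at the ends of a segment then have no common fixed point, so the resulting cover has no two poles at distance $d$.
\end{proof}

\section{Projections}

Throughout this section $Y$ is an $R$--sparse slit surface.

\subsection{From slit surfaces to negative curvature}

Near a pole the metric is $dr^2+\sinh^2(r)\,d\theta^2$ with $\theta\in\mathbb R/\pi\Z$. We smooth it as in the Gromov--Thurston $2\pi$--theorem. Since $\sinh 3>6$, there is a smooth function on $[0,3]$, with positive second derivative on $(0,3]$, that equals $2\sinh r$ near $0$ and $\sinh r$ near $3$. Fix one and use it in place of $\sinh r$.

This uniformly bilipschitz change gives $\wt Y$ a Riemannian metric whose curvature has a uniform negative upper bound. In particular $Y$ has genus at least two. Every ball of radius $R/10$ in $\wt Y$ is isometric to a ball in $\HH$ or in the smoothed quotient of $\HH$ by one half turn. We call these the \textbf{local models}. Geodesics in $\wt Y$ are taken in this metric, but lengths along slits are measured in the original one.

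Fix a closed geodesic $\beta_0$ in $O$ that misses the cone points.

\begin{lemma}\label{L:qg}
Slits in $\wt Y$, and lifts of $\beta_0$ to $\wt Y$, are uniform quasigeodesics. A slit has uniformly bounded overlap with any other slit and with any lift of $\beta_0$.
\end{lemma}

\begin{proof}
The lines and the lifts of $\beta_0$ form a locally finite $\Delta$--invariant family of geodesics in $\HH$, so distinct members have uniformly bounded overlap. Let $t\in\Delta$ be a half turn. A line through its center maps to a geodesic ray in $\HH/\langle t\rangle$. Any other member has bounded overlap with its image under $t$, so it maps to a uniform quasigeodesic. The statements therefore hold in the local models, and hence in $\wt Y$.
\end{proof}

\subsection{From slits to projections}

Cutting $\wt Y$ along a slit $D$ produces a boundary circle $\partial D$ and a \textbf{folding map} $f\colon\partial D\to D$. An interior point $p$ of $D$ has two preimages $p^\pm$. Their distance in $\partial D$ is twice the distance from $p$ to the nearer end of $D$.

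Choose two adjacent types. Collapsing these two sides of $O$ to points gives a sphere with one remaining cone point. Identify it with the double of an isosceles hyperbolic right triangle with legs longer than $4$, with the right angle at the remaining cone point. We do this once and for all, by a Lipschitz map that is a diffeomorphism after cutting along the two sides and blowing up their images, and that takes arclength on the boundary to a constant multiple of angle.

Collapsing the slits of these two types in $\wt Y$ gives a plane $Z$, to which we pull back the new metric. A slit becomes a cone point with angle proportional to its length, and so greater than $2\pi$. The remaining poles are more than $4$ from these cone points. Their $3$--balls are disjoint standard cones, since a short geodesic between two of them would give two poles in $\HH$ a uniformly bounded distance apart. We smooth these poles as before. Now $Z$ is CAT($-\kappa$) for a uniform $\kappa>0$. The group $\pi_1(Y)$ acts geometrically on it, so $\partial_\infty Z=\partial_\infty\wt Y$.

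If $D$ is one of the collapsed slits, its circle of directions in $Z$ is $\partial D$. Taking initial directions of geodesics defines a \textbf{projection}
\[
\pi_D\colon\partial_\infty\wt Y\to\partial D,
\]
which is a monotone map of degree one. The same rule defines $\pi_D$ on the surface $\wt Y$ cut along $D$. There it is the identity on $\partial D$ and is uniformly Lipschitz for the path metric. This is clear in a collar of $\partial D$, and elsewhere it follows from the CAT($0$) inequality.

A slit of type $v$ has two such projections, one for each type adjacent to $v$. Unless we say otherwise we use the types $v$ and $v+1$. The next three lemmas hold for both choices, and we enlarge $C$ so that it serves in all three.

\begin{lemma}\label{L:ray}
There is a uniform $C$ with the following property. Let $p\in D$ be at least $C$ from every pole. If a geodesic ray in $\wt Y$ leaves $p$ on the side of $p^+$, making an angle at least $\epsilon$ with $D$, then $\pi_D$ sends its endpoint within $C$ of $p^+$.
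\end{lemma}

\begin{proof}
It suffices to find, in each sector of angle $\epsilon/2$ at $p$ on either side of $D$, one ray for which the conclusion holds with a uniform error $C_0<C/2$. Indeed, we can then choose two such rays flanking the given one and a third on the other side of $D$, and use monotonicity.

Lift $p$ to $\HH$, and let $v$ be the type of $D$. By cocompactness there is an $L$ such that, for all $r\ge0$, any interval of directions at $p$ of length $e^{-r}/3$ has a subinterval of length $e^{-r-L}$ whose rays all cross a line of type $v$ at some time in $[r,r+L]$. Put $e^{-r_0}=\epsilon/2$ and $r_n=r_0+nL$. Let $\rho>3$ be a constant to be chosen, and take $C>r_0+\rho+10$.

Starting from the given sector $I_0$, we choose nested closed intervals $I_n$ of length $e^{-r_n}$ whose rays miss the $\rho$--balls about all poles within $r_n+\rho+10$ of $p$. Consider the poles at distance between $r_n+\rho+10$ and $r_{n+1}+\rho+10$ whose $\rho$--balls meet rays of $I_n$. They lie in a set of diameter bounded in terms of $L$ and $\rho$, so there is at most one. Its ball subtends less than a third of $I_n$. Choose a third of $I_n$ that misses it, and choose $I_{n+1}$ inside this third as in the previous paragraph. In the limit we get a ray that stays $\rho$ away from all poles, so it projects to a geodesic ray in $\wt Y$. It crosses lines of type $v$ with gaps at most $r_0+2L$.

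Cut this ray where it crosses lines of the two collapsed types. Each piece joins two different boundary lines of a complementary region of those lines. That region, with its boundary lines collapsed and the pulled back metric, is CAT($-1$). In it we replace the piece by the geodesic with the same endpoints. Modulo $\Delta$ only finitely many pairs of boundary lines occur. So the initial and final directions of the new geodesic are within a uniform $C_0$ of the endpoints of the piece. It turns through uniformly bounded angles at any cone points in its interior, and the uncollapsed vertices within $3$ of it are uniformly close to the piece in $\HH$. None of these bounds depends on $\rho$.

If $\rho$ and then $R$ are large, the new pieces therefore map to geodesics in $Z$. Consecutive ones meet at a slit that the ray crosses at least $\rho$ from its ends, so they make an angle at least $\pi$ there. Their union is the geodesic ray in $Z$ from $D$ to the endpoint of our ray, and it starts within $C_0$ of the appropriate preimage of $p$.
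\end{proof}

\begin{lemma}\label{L:nearest}
For $\zeta\in\partial_\infty\wt Y$, the two projections of $\zeta$ to $\partial D$ are within $C$ of each other, and $f\pi_D(\zeta)$ is within $C$ of the nearest point projection of $\zeta$ to $D$.
\end{lemma}

\begin{proof}
Choose points $p_1,\dots,p_m$ in order along $D$, far from the poles and from each other compared with the constants in Lemmas \ref{L:qg} and \ref{L:ray}, but cutting $D$ into segments of uniformly bounded length. Let $P_i$ be the geodesic perpendicular to $D$ at $p_i$. By Lemma \ref{L:ray} and monotonicity, the endpoints of the $P_i$ have the same cyclic order as the points $p_i^\pm$. They cut $\partial_\infty\wt Y$ into arcs, and on each arc both projections are uniformly close to one and the same $p_i^\pm$. This proves the first statement.

Each $P_i$ leaves the quasigeodesic $D$ orthogonally inside a large hyperbolic ball, so its nearest point projection is uniformly close to $p_i$. The same then holds for the regions bordering $P_i$ in the complement of $\bigcup P_j$. This proves the second statement.
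\end{proof}

Fix a nontrivial $\gamma\in\pi_1(Y)$, with fixed points $\gamma^\pm$ at infinity. The \textbf{angle} and the \textbf{run} of a slit $D$ are
\[
\ang(D)=d_{\partial D}\big(\pi_D(\gamma^-),\pi_D(\gamma^+)\big),
\qquad
\run(D)=d_{D}\big(f\pi_D(\gamma^-),f\pi_D(\gamma^+)\big).
\]
Note that $\run(D)\le\ang(D)$. If the angle exceeds a uniform constant, then $D$ lies on the axis of $\gamma$ in $Z$, so there are finitely many $\langle\gamma\rangle$--orbits of such slits.

\begin{lemma}\label{L:cross}
Suppose the slits $D$ and $D'$ cross at a point $p$ at least $C$ from every pole. Suppose $p$ lies between the points $f\pi_D(\gamma^\pm)$, more than $C$ from each. Then the points $\pi_{D'}(\gamma^\pm)$ are within $C$ of the two preimages of $p$ in $\partial D'$, one near each.
\end{lemma}

\begin{proof}
By Lemma \ref{L:ray}, the rays from $p$ to $\gamma^\pm$ make angles less than $\epsilon$ with $D$. By monotonicity they head toward opposite ends of $D$. Now apply Lemma \ref{L:ray} to $D'$.
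\end{proof}

\section{Moves}

\subsection{Special slits}\label{S:special}

Let $B$ be given by Proposition \ref{P:sparse}. By Lemma \ref{L:qg}, a lift of $\beta_0$ to $\wt B$ covers a homotopically nontrivial closed curve $\beta$ in $B$. Cyclic subgroups of $\pi_1(B)$ are separable \cite{Scott}. So after replacing $B$ by an unbranched cover to which $\beta$ lifts, we may assume that the distance between distinct lifts of $\beta$ to $\wt B$ is more than three times the diameter of any slit. Call a slit of $B$ \textbf{special} if it meets $\beta$, and \textbf{ordinary} otherwise. We use the same words for slits lying over these.

Choose a large prime $q$ and a proper coloring $\chi_0$ of $B$ modulo $q^2$. A \textbf{state} is a surface $Y_\chi$, where $\chi$ is a coloring modulo $q^2$ that agrees with $\chi_0$ modulo $q$. Properness depends only on the reduction modulo $q$, so \emph{every state is an $R$--sparse slit surface}.

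\begin{lemma}\label{L:special}
In the universal cover of a state, a segment of length at most $R$ in a slit has a uniformly bounded number of crossings with special slits.
\end{lemma}

\begin{proof}
The segment maps at most two-to-one into a slit $D$ of $\wt B$. All special slits meeting $D$ meet the same lift of $\beta$. If two of them, other than $D$, met $D$ at points far apart, that lift would have a long overlap with $D$, contrary to Lemma \ref{L:qg}.
\end{proof}

\subsection{From half twists to mapping classes}

For each slit $D$ of $B$, let $\sigma_D$ be the half twist supported in a thin disk about $D$. We take the disks of disjoint slits to be disjoint, those of ordinary slits to miss $\beta$, and all of them to miss a basepoint. The map $\sigma_D$ carries a coloring $\chi$ to a coloring $\chi'$. It lifts to a homeomorphism $Y_\chi\to Y_{\chi'}$ that preserves the labels of the sheets over the basepoint.

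The orbifold group of $B$ is generated by loops outside the disk together with the half turns $t_k$ along one line over $D$. The twist fixes the former and shifts the index of the latter by one. By \eqref{E:centers}, $\sigma_D^q$ does not change $\chi$ modulo $q$, so it permutes the states. Likewise $\sigma_D^{q^2}$ fixes $\chi$. Its lift is supported in the preimage of the disk, which is a disk, so the lift is isotopic to the identity.

Let $M_v$ be the group of functions from the set of slits of type $v$ in $B$ to $\Z/q$, and let $\M$ be the pentagon product of the $M_v$. Let $a\in M_v$ act by the lift of
\[
\prod_D\sigma_D^{\,q\,a(D)} .
\]
Slits of equal or adjacent types are disjoint, so this defines an action of $\M$, up to isotopy, on the disjoint union of the states. We compose maps from left to right. The stabilizer of a state $Y$ has finite index in $\M$ and maps to $\Mod(Y)$.

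Suppose a syllable $a$ of type $v$ takes $Y$ to $Y'$. Away from the disks this map is an isomorphism of covers of $B$. It therefore identifies the surfaces obtained by cutting $\wt Y$ and $\wt Y'$ along their slits of type $v$, with their unsmoothed metrics. In particular it identifies the circles $\partial D$ for slits $D$ of types $v$ and $v\pm1$. We carry $\gamma$ to $Y'$, use primes for quantities measured there, and write $a(D)$ for the value of $a$ on the image of $D$ in $B$.

\begin{lemma}\label{L:move}
If $D$ has type $v\pm1$, then its folding map is unchanged and $\pi_D$ changes by at most $2C$. If $D$ has type $v$, then $\pi_D$ is unchanged. If moreover $a(D)\neq0$, then the new ends of $D$ are at least $R$ from the old ones in $\partial D$, and
\[
\max\{\run(D),\run'(D)\}\ge\min\{\ang(D),R\}.
\]
\end{lemma}

\begin{proof}
For a pair of adjacent types containing $v$, the plane $Z$ is the same for $Y$ and $Y'$, and so are its projections. With Lemma \ref{L:nearest}, this gives the first two statements.

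Let $\ell>R$ be the length of the image of $D$ in $B$. Write $\partial D=\mathbb R/2q^2\ell\,\Z$ so that the old folding identifies $x$ with $-x$, and let $\|x\|$ be the distance to $0$. By \eqref{E:centers}, the new folding identifies $x$ with $2s-x$, where $s=\pm q\,a(D)\ell$. If $a(D)\ne0$, then $\|2s\|\ge2R$. With $x,y$ the projections of $\gamma^\pm$, we have
\[
\run(D)=\min\{\|x-y\|,\|x+y\|\},\qquad
\run'(D)=\min\{\|x-y\|,\|x+y-2s\|\},
\]
and the inequality follows.
\end{proof}

\section{Pseudo-Anosov words}

Call a syllable of $\M$ \textbf{admissible} if it is nonzero on every ordinary slit of its type, and \textbf{full} if it is nonzero on every slit of its type.

\begin{theorem}\label{T:pA}
The following holds when $R$ is large enough. Let $w$ be a periodically reduced word in admissible syllables that fixes a state $Y$. Suppose every periodic shuffle of $w^\infty$ contains twelve consecutive full syllables. Then $w$ acts on $Y$ as a pseudo-Anosov mapping class.
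\end{theorem}

We will show that no curve is periodic. The first lemma says that long runs multiply, and the second describes curves that have none. In both, $\gamma$ is a nontrivial element of the fundamental group of a state, and ``orbit'' means $\langle\gamma\rangle$--orbit.

\begin{lemma}\label{L:spread}
There is a uniform $A\ge100C$ with the following property. Suppose there are $n$ orbits of slits of type $v$ with run at least $A$, and let $u$ be transverse to $v$. Then there are at least $2n$ orbits of ordinary slits of type $u$ with angle at least $10A$ and run at most $2C$.
\end{lemma}

\begin{proof}
In each such slit $D$ of type $v$, choose equivariantly a segment of length $A$ between the points $f\pi_D(\gamma^\pm)$. It has at least $A/3$ crossings $p$ with slits $D'$ of type $u$. Discard a crossing if it is within $C$ of a pole or of an end of the segment, if $D'$ is special, or if $p$ is within $6A$ of an end of $D'$.

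When $R$ is large compared with $A$, at most one pole is involved in these conditions, and at most one slit of type $u$ ends there. By Lemmas \ref{L:qg} and \ref{L:special}, we have discarded at most $C_1$ crossings, with $C_1$ uniform and independent of $A$.

For the remaining crossings, Lemma \ref{L:cross} gives $\ang(D')\ge12A-2C$ and $\run(D')\le2C$. It also places $p$ within $C$ of $f\pi_{D'}(\gamma^+)$, so each $D'$ arises from at most a uniform number $C_2$ of crossings. As $\langle\gamma\rangle$ acts freely on slits, it suffices to take $A/3-C_1\ge2C_2$.
\end{proof}

Say a state is \textbf{calm} if all its slits of types $0$ and $2$ have angle less than $2A$.

\begin{lemma}\label{L:calm}
There is a uniform $A'$ such that the following hold in a calm state.
\begin{enumerate}
\item[(i)] There are distinct slits $D_1,D_2$ of type $1$, each with run at least $R/4$, and a pole within $A'$ of both $f\pi_{D_1}(\gamma^+)$ and $D_2$.
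\item[(ii)] If $D$ has type $1$ and run at least $R/8$, then $f\pi_D(\gamma^+)$ is within $A'$ of a pole.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\wt\gamma$ be the axis of $\gamma$ in $\wt Y$, and remove from it the balls of radius $A+2C+3$ about the poles. The remaining pieces meet no slit of type $0$ or $2$. Otherwise, by the choice of $\epsilon$, the axis would cross such a slit at an angle at least $\epsilon$ and at least $A+2C$ from every pole, and Lemma \ref{L:ray} would contradict calmness.

So each piece stays within $2$ of a slit of type $1$. Slits are compact, so the pieces are bounded, and some two consecutive pieces follow different slits $D_1$ and $D_2$, in this order. Each piece joins the balls about two different poles, so it has length at least $R/2$. Since $D_1$ and $D_2$ have bounded overlap, Lemma \ref{L:nearest} gives (i).

For (ii), Lemma \ref{L:nearest} says that $\wt\gamma$ fellow travels $D$ for a long time, up to a point $x$ near $f\pi_D(\gamma^+)$ and no further. If $x$ were far from every pole, it would lie deep inside a piece. The slit followed by that piece would have long overlap with $D$ and so equal $D$. Then $\wt\gamma$ would follow $D$ well past $x$.
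\end{proof}

\begin{lemma}\label{L:three}
Let $Y$ be a state, and let $Y^0$ and $Y^2$ be obtained from it by full syllables of types $0$ and $2$. Then $Y$, $Y^0$, and $Y^2$ are not all calm.
\end{lemma}

\begin{proof}
Suppose they are. In $\wt Y$ take $D_1$, $D_2$, and a pole $Q$ as in Lemma \ref{L:calm}(i). Let $x=f\pi_{D_1}(\gamma^+)$, and let $y\in D_2$ be within $A'$ of $Q$. We work in the local model $\HH/\langle t\rangle$ at $Q$.

We claim there are lifts $\hat x,\hat y\in\HH$ such that no two distinct lines $m$ and $tm$ both separate them. Otherwise, testing both lifts of $y$, we find half planes $H,H'$, bounded by lines and missing the center of $t$, with
\[
\hat x\in H\cap H',\qquad \hat y\in tH\cap H'.
\]
Since $H\cap tH$ and $H'\cap tH'$ are empty, $H'$ is not nested with $H$ or with $tH$. So $\partial H'$ crosses both $\partial H$ and $t\partial H$, and hence so does $t\partial H'$. These four lines bound a right-angled quadrilateral, which is impossible.

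Project the segment $[\hat x,\hat y]$ to a path $\eta$ from $x$ to $y$, perturbed to miss $Q$. It has uniformly bounded length. By the claim and Lemma \ref{L:qg}, it crosses at most once each slit of type $0$ or $2$ that does not end at $Q$. It crosses some slit of type $0$ or $2$, because $D_1\ne D_2$. Let $D$ be the first, and let $v$ be its type.

We show that $D$ ends at $Q$. If not, $\eta$ crosses $D$ exactly once, at least $R/2$ from its ends. Work in the plane $Z$ for the types $1$ and $v$. As $\pi_D$ is Lipschitz, the directions from $D$ to $D_1$ and to $D_2$ are uniformly close to the two preimages of the crossing, so they are at least $R/2$ apart. Thus $D$ lies on the geodesic from $D_1$ to $D_2$. That geodesic is part of the axis of $\gamma$, so $\ang(D)\ge R/2-2C$. This contradicts the calmness of $Y$.

Following $\eta$ to $\partial D$, and then $\partial D$ to $Q$, gives a path of uniformly bounded length in $\wt Y$ cut along the slits of type $v$. This path survives in $\wt Y^v$. There its endpoint is an interior point of $D$, by Lemma \ref{L:move}, so it is not a pole. But it still lies over a pole of $B$, and so do all poles of $\wt Y^v$. Since $B$ is $R$--sparse, no pole of $\wt Y^v$ is within $R$ of this endpoint. On the other hand, in $\wt Y^v$ the slit $D_1$ has run at least $R/8$, and $f\pi_{D_1}(\gamma^+)$ is within $2C$ of $x$. This contradicts Lemma \ref{L:calm}(ii).
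\end{proof}

The last lemma is a normal form. It keeps the errors in Lemma \ref{L:move} from accumulating.

\begin{lemma}\label{L:form}
If $w$ is periodically reduced, then $w^\infty$ has a periodic shuffle
\[
\cdots h_0\,\omega_0\,h_1\,\omega_1\,h_2\cdots
\]
in which $h_i$ and $h_{i+1}$ are syllables of transverse types, and $\omega_i$ is a word of at most two syllables, of types adjacent to that of $h_i$. The last syllable of a nonempty $\omega_i$ is transverse to $h_{i+1}$. If $\omega_i$ has two syllables, the first is not transverse to $h_{i-1}$.
\end{lemma}

\begin{proof}
Partially order the syllables of $w^\infty$ by writing $a\prec b$ if $a$ precedes $b$ in every shuffle. Among chains invariant under translation by the length of $w^2$, choose one $(h_i)$ with the most orbits. It has at least two orbits. If $a\prec b$ with nothing between them, their types are transverse, as the word is reduced. This applies to $h_i$ and $h_{i+1}$.

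Every type that occurs is transverse to another that occurs. Transversality is a $5$--cycle, so it connects all the types that occur. Hence each syllable lies below some $h_i$ and above another. Let $\omega_i$ consist of the syllables off the chain that are below $h_{i+1}$ and not below $h_i$, in their original order. This defines a periodic shuffle. By maximality, the syllables of $\omega_i$ are incomparable with $h_i$. So their types are adjacent to that of $h_i$, and they alternate between the two such types. Nothing lies between the last of them and $h_{i+1}$.

One of these two types is transverse to that of $h_{i-1}$. So if $\omega_i$ had three or more syllables, or two with the first transverse to $h_{i-1}$, its last two syllables would form a chain between $h_{i-1}$ and $h_{i+1}$. Using these in place of $h_i$, throughout its orbit, would contradict maximality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:pA}]
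If the mapping class is not pseudo-Anosov, the conjugacy class of some nontrivial $\gamma$ is periodic. Put $w^\infty$ in the form of Lemma \ref{L:form} and carry $\gamma$ along it. Let $Y_i$ be the state just before $h_i$.

Let $n_i$ be the number of orbits of slits in $\wt Y_i$ that have the type of $h_{i-1}$ and run at least $A$. Lemma \ref{L:spread} gives at least $2n_i$ orbits of ordinary slits of the type of $h_i$ with angle at least $10A$ and run at most $2C$. By Lemma \ref{L:move}, these have run at least $10A$ after $h_i$, and at least $10A-8C$ after $\omega_i$. So $n_{i+1}\ge2n_i$. The sequence $n_i$ is periodic, so it vanishes. The same argument applies with time reversed. Thus every slit of the type of $h_i$ has run less than $A$ in both $Y_i$ and $Y_{i+1}$. Lemma \ref{L:move} now gives:
\begin{itemize}
\item[$(*)$] If $h_i$ is full, then all slits of its type have angle less than $2A$ in $Y_i$, in $Y_{i+1}$, and in any state obtained from either by one syllable of adjacent type.
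\end{itemize}

By hypothesis we may assume that $h_1,\dots,h_4$ are full. We claim that $\omega_2$ is empty and that $h_3$ has the type of $h_1$. Our lemmas are symmetric in the types, so we may assume that $h_1$ and $h_2$ have types $2$ and $0$. By Lemma \ref{L:form}, the possible sequences of types in $\omega_2h_3$ are
\[
(2),\qquad (3),\qquad (1,3),\qquad (4,2),\qquad (1,4,2).
\]
If the sequence begins with $1$, shuffle that syllable in front of $h_2$. By $(*)$ the state just before $h_2$ is calm, so by Lemma \ref{L:calm} it has a slit of type $1$ with run at least $R/4$.

In the second and third cases this slit still has run at least $A$ in $Y_3$. In the last two cases, Lemmas \ref{L:spread} and \ref{L:move} produce from it a slit of type $4$ with run at least $A$ in $Y_3$. In all four cases, Lemma \ref{L:spread} then gives a slit of the type of $h_3$ with angle at least $10A$ in $Y_3$, contrary to $(*)$. This proves the claim.

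For the same reason, $\omega_3$ is empty and $h_4$ has the type of $h_2$. By $(*)$, the states $Y_2$, $Y_3$, and $Y_4$ are calm. They contradict Lemma \ref{L:three}.
\end{proof}

\section{Surface groups}

We now find the abstract group to which Theorem \ref{T:pA} will be applied.

\begin{proposition}\label{P:group}
There are a pentagon product $W$ of finite groups, a finite index subgroup $P<W$, a homomorphism $\phi\colon P\to\Z$, and subgroups $F<G<\ker\phi$ with the following properties. The group $G$ is a closed orientable surface group, $F$ is finitely generated, free, and nonabelian, and $F$ is normalized by some $c\in P$ with $\phi(c)\ne0$.
\end{proposition}

These properties persist if we replace $P$ by a finite index subgroup, intersect $F$ and $G$ with it, and replace $c$ by a power.

\subsection{A fibered group}

Let $W_0$ be the pentagon product of elementary abelian $2$--groups of orders $2,8,4,4,8$, in cyclic order, and let $X_0$ be its building. This is a hyperbolic right-angled Coxeter group.

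\begin{lemma}\label{L:fiber}
Some finite index subgroup $K_0<W_0$ maps onto $\Z$ with finitely generated nonabelian free kernel $F_0$.
\end{lemma}

\begin{proof}
Let $y_v$ be the reciprocal of the order of the $v$th group. Then
\[
1-s\sum y_v+s^2\sum y_vy_{v+1}=(1-s)(1-s/4).
\]
At $s=1$ the left side is the Euler characteristic of $W_0$, which is therefore zero. For general $s$ it is the reciprocal of the growth series of the pentagon reflection group, evaluated at the parameters $t_v$ with $t_v/(1+t_v)=sy_v$. The series thus converges for $0\le s<1$. At $s=1$ the $t_v$ are the reciprocals of the thickness parameters of $X_0$, so these reciprocals lie in the closure of the region of convergence.

In that range, the $L^2$--cohomology of a building whose apartments are planes is concentrated in degree two \cite[Main Theorem and \S13]{DDJO}. So all $L^2$--Betti numbers of $W_0$ vanish.

Right-angled Coxeter groups are virtually RFRS \cite{Agol}. By D.~Kielak's theorem \cite{Kielak}, an infinite finitely generated virtually RFRS group with vanishing first $L^2$--Betti number virtually maps onto $\Z$ with finitely generated kernel. Take the finite index subgroup $K_0$ inside the commutator subgroup of $W_0$. It then has a finite aspherical $2$--complex of Euler characteristic zero. For such a group a finitely generated kernel of a map onto $\Z$ is of type $FP_2$ \cite{Koch}, and hence free \cite{Bieri}. It is nonabelian because $W_0$ is nonelementary hyperbolic.
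\end{proof}

\subsection{From the fiber to a closed surface}

\begin{proof}[Proof of Proposition \ref{P:group}]
Write $F_0$ as the fundamental group of a compact orientable surface, and fix a large $L$. Cyclic subgroups of $W_0$ are separable. So there is a finite index normal subgroup $K<K_0$ such that, for each boundary element $w$, we have $K\cap\langle w\rangle\le\langle w^2\rangle$, and every element of $K\setminus\langle w\rangle$ moves the axis of $w$ to distance at least $L$ from itself. The group $F=F_0\cap K$ is the fundamental group of a compact surface $\Sigma_0$, with boundary elements $w_1,\dots,w_b$.

Form $W$ from $W_0$ by multiplying the group of each type $v$ by $(\Z/2)^b$, with new generators $\tau_v^1,\dots,\tau_v^b$. Let $X\supset X_0$ be its building, and let $r\colon W\to W_0$ be the retraction killing the new generators.

We attach a plane along each $w_i$, following P.~Scott's reflection trick \cite{Scott}. The combinatorial convex hull $\Omega_i\subset X_0$ of a $w_i$--invariant geodesic gallery is isometric to a convex union of pentagons in $\HH$, on which $w_i$ acts cocompactly by a translation. We choose these galleries among the translates of finitely many fixed ones, so $\Omega_i$ lies within a distance of the axis of $w_i$ that does not depend on $L$.

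To a side of $\Omega_i$ of type $v$, bordering a chamber $g$ of $\Omega_i$, assign the involution $g\tau_v^ig^{-1}$. It depends only on the side, and the involutions of sides that meet commute. Let $\Phi_i$ be the cocompact group of isometries of $\HH$ generated by $w_i$ and the reflections in the sides of $\Omega_i$. We obtain a homomorphism $\Phi_i\to W$ and an equivariant map $\HH\to X$. This map takes neighboring pentagons to distinct neighboring chambers, so it is an isometric embedding. Call its image $\Pi_i$.

A shortest path from a point of $\Pi_i$ to $\Omega_i$ arrives at an angle at least $\pi/2$ from every direction in $X_0$. So it is also a shortest path to $X_0$. Moreover, suppose $x$ lies in a $K$--translate of $\Pi_i$ and $x'$ in a $K$--translate of $\Pi_j$, with $j\ne i$. Killing the generators $\tau^j_v$ gives a $1$--Lipschitz map of $X$ that fixes $x$ and sends $x'$ into $X_0$. Therefore
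\begin{equation}\label{E:diverge}
d(x,x')\ge d(x,X_0).
\end{equation}

The kernel of the map $\Phi_i\to(\Z/2)^5$ that kills $w_i$ and records the types of the reflections is a closed orientable surface group. By separability it has a finite index subgroup $\pi_1(\Sigma_i)$ that contains $w_i$ and in which every element outside $\langle w_i\rangle$ moves the axis of $w_i$ to distance at least $L$ from itself. Amalgamate $K$ with each $\pi_1(\Sigma_i)$ along $\langle w_i\rangle$.

We claim that the resulting group injects into $W$ when $L$ is large. A reduced path in its Bass--Serre tree gives a sequence of translates of $X_0$ alternating with translates of the $\Pi_i$. Cross each plane along the common perpendicular of its two attaching axes, which has length at least $L$, and cross each translate of $X_0$ by a geodesic. The perpendiculars leave the neighboring translates of $X_0$ at unit speed, up to a bounded error. If two consecutive perpendiculars have feet less than $L$ apart, then their planes have different indices, and they diverge by \eqref{E:diverge}. So the path is a quasigeodesic on the scale $L/2$, with constants independent of $L$. It is therefore a global quasigeodesic and cannot close up. This proves the claim.

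Cut each $\Sigma_i$ along the simple closed geodesic $w_i$. Glue its two boundary curves to the $i$th boundary curves of two oppositely oriented copies of $\Sigma_0$, matching orientations. A component of the result containing a copy of $\Sigma_0$ is a closed orientable surface. Each of its pieces is $\pi_1$--injective in its vertex group, and distinct boundary lines in the universal cover of a piece give distinct edges of the Bass--Serre tree. So the fundamental group $G$ of this surface injects into the amalgam, and it contains $F$.

Finally, $r(G)=F$. Let $P=r^{-1}(K)$, let $\phi$ be $r$ followed by $K\to K/F\cong\Z$, and let $c$ be any element of $K\setminus F$.
\end{proof}

\subsection{Special walls}

We may assume that $P$ lies in the kernel of $W\to\prod E_v$ and, after conjugating, that $c$ preserves a geodesic gallery $\mathfrak g$ through the identity chamber. Call a wall \textbf{special} if it is a $P$--translate of a wall crossed by $\mathfrak g$.

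\begin{lemma}\label{L:walls}
After replacing $P$ by a finite index subgroup containing $c$, the following holds. If $1\ne g\in\ker\phi$, then every $g$--invariant geodesic gallery has twelve consecutive steps that cross no special wall.
\end{lemma}

\begin{proof}
We use a combination argument in the manner of R.~Gitik \cite{Gitik}. View $\mathfrak g$ as a path, and let it cross the walls $H_1,\dots,H_m$ in one period, at points $x_1,\dots,x_m$. Distinct walls have bounded overlap. So do $\mathfrak g$ and $H_j$, for otherwise a power of $c$ would preserve $H_j$, and $\mathfrak g$ would cross it twice.

Given $L$, let $J_j$ be a finite index subgroup of the stabilizer of $H_j$ in $P$ whose nontrivial elements move $x_j$ at least $L$. The free product $\langle c\rangle*J_1*\cdots*J_m$ acts cocompactly on a tree $\T$ made of copies of $\mathfrak g$ and of the $H_j$, glued at copies of the $x_j$. There is an equivariant map $\T\to X$. Distinct copies of $\mathfrak g$ are at least $L$ apart in $\T$. By the bounds on overlaps, the map is a quasiisometric embedding for large $L$, with constants independent of $L$.

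The image $U$ of the free product is thus quasiconvex, and hence separable. Replace $P$ by a finite index subgroup containing $U$ in which every element outside $U$ moves the image of $\T$ to distance at least $L$ from itself. The special walls are now the walls in the $P$--translates of $\T$.

Suppose a biinfinite geodesic gallery crosses a special wall at least once in every twelve steps. Two consecutive such crossings are a bounded distance apart and lie on distinct walls. For large $L$, they therefore lie in the same translate of $\T$, a bounded distance from the same copy of $\mathfrak g$. That copy cannot change from one pair of crossings to the next. So the gallery stays a bounded distance from a $P$--translate of $\mathfrak g$. If it is invariant under $1\ne g\in P$, then a power of $g$ is conjugate in $P$ to a nontrivial power of $c$, and $\phi(g)\ne0$.
\end{proof}

\section{Purely pseudo-Anosov subgroups}

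\begin{theorem}\label{T:main}
For some $S$ there is a purely pseudo-Anosov closed surface group $G<\Mod(S)$ such that $\Gamma_G$ embeds in no word hyperbolic group.
\end{theorem}

We deduce this from the next theorem.

\begin{theorem}\label{T:normal}
For some $S$ there are a purely pseudo-Anosov closed surface group $G<\Mod(S)$, a finitely generated nonabelian free subgroup $F<G$, and a reducible mapping class $c$ of infinite order with $cFc^{-1}=F$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main} from Theorem \ref{T:normal}]
We show that already $\Gamma_F$ has no embedding $\iota$ in a hyperbolic group. Suppose it has one. Write $N=\pi_1(S,z)$ and regard $\Mod(S,z)$ as a subgroup of $\Aut(N)$. After passing to a power, $c$ has a lift $\hat c\in\Mod(S,z)$ that fixes a nontrivial $b\in N$. This lift normalizes $\Gamma_F$.

Let $1\ne u\in F$. By Thurston's hyperbolization theorem, $\Gamma_{\langle u\rangle}$ is the fundamental group of a closed hyperbolic $3$--manifold. T.~Delzant \cite{Delzant} showed that a hyperbolic group has only finitely many conjugacy classes of subgroups isomorphic to a given one-ended finitely presented group. By Mostow rigidity, $\Gamma_{\langle u\rangle}$ has finite outer automorphism group. So two of its embeddings
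\[
x\mapsto\iota(\hat c^{\,n}x\,\hat c^{\,-n}),\qquad n\in\Z,
\]
are conjugate. Restricting to $N$, we find $j>0$ and an element $\lambda$ of the hyperbolic group with
\[
\iota(\hat c^{\,j}(x))=\lambda\,\iota(x)\,\lambda^{-1}\qquad\text{for all }x\in N .
\]
Taking $x=b$ shows that $\lambda$ centralizes $\iota(b)$. That centralizer is virtually cyclic, so $\lambda^k$ is a power of $\iota(b)$ for some $k>0$. Then $\hat c^{\,jk}$ is an inner automorphism of $N$, and $c$ has finite order. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:normal}]
Take $W$, $P$, $\phi$, $F$, $G$, and $c$ from Proposition \ref{P:group}, adjusted as in Lemma \ref{L:walls}. Take $R$ as in Theorem \ref{T:pA}. Choose $B$, $q$, and $\chi_0$ as in \S\ref{S:special}, with $q$ larger than the order of each factor $E_v$ of $W$. Fix injective functions $\nu_v\colon E_v\to\Z/q$. For a chamber $g\in W$, let $g_v$ be its coordinate in $E_v$ under $W\to\prod E_v$.

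To a step from a chamber $g$ to a chamber $g'$ across a wall $H$ of type $v$, assign the syllable $a\in M_v$ given by
\[
a(D)=
\begin{cases}
0 & \text{if $H$ and $D$ are both special,}\\
\nu_v(g'_v)-\nu_v(g_v) & \text{otherwise.}
\end{cases}
\]
There are ordinary slits of every type, by Lemma \ref{L:special}, so $a$ is nontrivial. It is admissible, and it is full unless $H$ is special.

The assignment is $P$--invariant. It is additive on steps across a common edge, and it agrees on opposite steps of a gallery of length four around a vertex. So it defines a homomorphism $P\to\M$. Put $S=Y_{\chi_0}$. The stabilizer $P_1<P$ of this state has finite index, and we obtain a homomorphism
\[
\psi\colon P_1\to\Mod(S).
\]
Replace $F$ and $G$ by their intersections with $P_1$, and $c$ by a power lying in $P_1$. We keep the same special walls.

Let $1\ne g\in G$. One period of a $g$--invariant geodesic gallery gives a periodically reduced word in admissible syllables, which is conjugate in $\M$ to the image of $g$. Its periodic shuffles come from geodesic galleries invariant under powers of $g$. By Lemma \ref{L:walls}, each contains twelve consecutive full syllables. Theorem \ref{T:pA} shows that $\psi(g)$ is pseudo-Anosov. So $\psi$ is injective on $G$, and $\psi(G)$ is purely pseudo-Anosov.

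The gallery $\mathfrak g$ crosses only special walls. So $\psi(c)$ is the lift of a product of half twists about ordinary slits, and this product is the identity on $\beta$. Hence $\psi(c)$ permutes the finitely many closed curves covering $\beta$. These are homotopically nontrivial, so $\psi(c)$ is not pseudo-Anosov.

If $\psi(c^k)$ were trivial for some $k>0$, then for every $u\in F$ the commutator $[c^k,u]\in F$ would lie in the kernel of $\psi$, and so be trivial. The infinite order element $c^k$ would then centralize a nonabelian free subgroup of the hyperbolic group $W$, which is impossible. So $\psi(c)$ has infinite order and is reducible. It normalizes $\psi(F)$, as required.
\end{proof}

\end{document}
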